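\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{remark}
\newtheorem{oss}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Imm}{Im}
\title{Locally minimizing closed geodesics on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact simply connected hyperk\"ahler manifold of any dimension. We prove that every closed curve in $X$ can be contracted through curves of no greater length. Hence $X$ has no stable closed geodesic and no stable family of them, contrary to a prediction of Gao and Douglas. In real dimension eight we show that even a degenerate local minimum of the length forces the K\"ahler classes into a rational subspace of $H^2(X)$ of dimension at most six. Finally we show that such degenerate minima do occur, with holonomy $Sp(2)$ and with holonomy $Sp(n)$ for infinitely many $n$.
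\end{abstract}

\section{Introduction}

This paper decides whether a closed geodesic on a compact simply connected hyperk\"ahler manifold can be stable.

In negative sectional curvature all closed geodesics minimize length, while on a K\"ahler manifold with positive holomorphic sectional curvature none does so even locally. For Ricci-flat K\"ahler metrics the second variation has no sign, and the metrics are not known explicitly. The first results concern real dimension four. Bourguignon and Yau \cite{by} varied a closed geodesic $\gamma$ in the directions $I\gamma',J\gamma',K\gamma'$, and found that the curvature vanishes along $\gamma$ when its second variation is nonnegative. Bourguignon \cite[Th\'eor\`eme 2.9]{bou} then excluded local minima on K3 surfaces; see the account in \cite{lye}. Lye \cite{lye} and Oliveira \cite{oli} studied closed geodesics on K3 surfaces close to a degeneration. In arbitrary dimension, Gao and Douglas were led by the winding states of sigma models to the following conjecture, which covers hyperk\"ahler manifolds as well.

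\begin{conj}[\cite{gd}]\label{conj:gd}
A compact Calabi--Yau manifold of real dimension $D$ has nontrivial closed geodesics which are local minima of the length. The number of those of length less than $L$ grows like $L^D$.
\end{conj}

Gao and Douglas allow the geodesics to be isolated or to come in families, and two notions have to be distinguished. A \emph{loop} is a piecewise smooth map $c\colon\RR/\ZZ\to X$, and its energy is $\En(c)=\frac12\int|c'|^2$. Closed geodesics are always nonconstant.

\begin{defn}
A closed geodesic is \emph{locally minimizing} if no loop uniformly close to it has smaller energy, or equivalently smaller length. A \emph{stable family} is a nonempty compact set $Z$ of closed geodesics of equal energy, such that every loop close to $Z$ and not in $Z$ has larger energy.
\end{defn}

The rotations of an isolated local minimum form a stable family, and so does any compact nondegenerate critical manifold of index zero. Our main result holds in every dimension and for every deformation type, known or not.

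\begin{thm}\label{thm:main}
Let $X$ be a compact simply connected hyperk\"ahler manifold. Every loop in $X$ can be contracted to a point through loops of no greater energy, and also through loops of no greater length. In particular $X$ has no stable family of closed geodesics.
\end{thm}

This leaves room for a local minimum which slides, at constant length, to an unstable geodesic. In dimension eight Hodge theory makes this exceptional.

\begin{thm}\label{thm:eight}
Let $X$ be a compact manifold of real dimension $8$ with holonomy $Sp(2)$, and let $\gamma$ be a locally minimizing closed geodesic. Then $\gamma$ lies on a flat $4$-torus immersed triholomorphically in $X$. Moreover the classes $[\omega_I],[\omega_J],[\omega_K]$ lie in a subspace of $H^2(X,\RR)$ which is defined over $\QQ$ and has dimension at most $6$. Thus, if $b_2(X)\geq7$, a generic hyperk\"ahler metric on $X$ has no locally minimizing closed geodesic.
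\end{thm}

So Conjecture \ref{conj:gd} fails, even in its weakest reading, for generic metrics of both known types in dimension eight. However, the word ``generic'' cannot be removed, so the four-dimensional theorem of Bourguignon does not extend.

\begin{thm}\label{thm:exist}
Let $n=a^2+ab+b^2+1$ with $a,b\in\ZZ$ and $3\nmid n-1$, so that $n=2,5,8,14,\dots$. There is a manifold of $K3^{[n]}$-type with a hyperk\"ahler metric which has a locally minimizing closed geodesic.
\end{thm}

For $n\geq3$ we do not determine which metrics have such degenerate minima.

Section \ref{sec:prel} fixes notation. In Section \ref{sec:flats} we show that a local minimum lies on a flat quaternionic line. In dimension four this already is a contradiction. In higher dimension such lines exist, and Sections \ref{sec:curv} and \ref{sec:contr} prove Theorem \ref{thm:main} by studying the curvature along them. Theorems \ref{thm:eight} and \ref{thm:exist} are proved in Sections \ref{sec:eight} and \ref{sec:ex}.

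\section{Preliminaries}\label{sec:prel}

\subsection{Hyperk\"ahler manifolds}

Throughout, $X$ is a compact hyperk\"ahler manifold of real dimension $4n$. The quaternions $\HH=\langle1,I,J,K\rangle$ act on $TX$ by parallel endomorphisms, and the metric is real analytic. We call $X$ \emph{irreducible} if its holonomy is $Sp(n)$. In that case $H^{2,0}(X,I)$ is spanned by $\sigma=\omega_J+i\omega_K$. A simply connected $X$ is a product of irreducible ones \cite{beau}.

The endomorphisms $R(v,w)$ commute with $\HH$, and $R(qv,qw)=R(v,w)$ for unit quaternions $q$. We put $\kappa(v,w)=\langle R(w,v)v,w\rangle$.

\begin{lem}\label{lem:curv}
For all $v,w\in T_xX$ we have
\begin{equation}\label{eq:bisec}
\langle R(v,Iv)Iw,w\rangle=\kappa(v,w)+\kappa(v,Iw)=-\kappa(v,Jw)-\kappa(v,Kw),
\end{equation}
and likewise after a cyclic permutation of $I,J,K$. Consequently
\begin{equation}\label{eq:sum}
\sum_{q=I,J,K}\kappa(v,qv)=0,\qquad 2\kappa(v,w)=\sum_{q=I,J,K}\langle R(v,qv)qw,w\rangle .
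\end{equation}
\end{lem}
\begin{proof}
The first equality is the usual formula for the bisectional curvature of a K\"ahler metric. Its left side changes sign when $w$ is replaced by $Jw$, which gives the second. Both parts of \eqref{eq:sum} follow.
\end{proof}

We also use the following description of the curvature \cite{sal,hs}. One has $TX\otimes\CC=E\otimes S$, where $S$ is trivial of rank $2$. Both factors carry a parallel symplectic form $\varepsilon$ and a compatible quaternionic structure $j$, and the metric is $\varepsilon\otimes\varepsilon$. There is a section $\Omega$ of $\Sym^4E^*$, real with respect to $j$, such that
\[
R(e\otimes s,e'\otimes s')=\varepsilon(s,s')\,\Omega(e,e')\otimes\mathrm{id}_S .
\]
Here the quadratic form $\Omega(e,e')$ is viewed as an endomorphism of $E$ by means of $\varepsilon$. The second Bianchi identity says that $(\nabla_{z_0\otimes s}\Omega)(z_1,\dots,z_4)$ is symmetric in $z_0,\dots,z_4$.

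Let $\Theta$ be the $(0,2)$-form on $(X,I)$ obtained by contracting the $(2,2)$-form $\tr R\wedge R$ with the holomorphic bivector $\sigma^{-1}$. It is $\bar\partial$-closed, and up to a constant it is the Rozansky--Witten form of the theta graph.

\begin{lem}[\cite{hs}]\label{lem:theta}
If $X$ is irreducible, then $\Theta=b\bar\sigma+\bar\partial\eta$ for a $(0,1)$-form $\eta$ and a constant $b\neq0$.
\end{lem}

Indeed $\bar\sigma$ spans $H^{0,2}(X)$, and $b$ is a nonzero multiple of $\|R\|^2_{L^2}$.

\subsection{Broken geodesics}\label{ssec:broken}

The material here is standard, see \cite[\S16]{mil}. Let $\mathcal P\subset X^k$ be the open set of tuples $x=(x_i)_{i\in\ZZ/k}$ in which consecutive points are closer than the injectivity radius. We identify $x$ with the broken geodesic $c$ such that $c(i/k)=x_i$. The energy $\En=\frac k2\sum d(x_i,x_{i+1})^2$ is real analytic on $\mathcal P$. Given $e$, for large $k$ the set $\{\En\leq e\}\subset\mathcal P$ is compact, and any loop of energy at most $e$ can be deformed into it without increasing the energy.

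Let $v_i^-$ and $v_i^+$ be the incoming and outgoing velocities of $c$ at $x_i$. Then
\[
\nabla\En=(v_i^--v_i^+)_i .
\]
The Hessian of $\En$ on a vector $(\xi_i)$ is the minimum of the index form
\[
\mathcal I_c(\psi)=\int\big(|\nabla_t\psi|^2-\kappa(c',\psi)\big)\,dt
\]
over the continuous piecewise smooth fields $\psi$ along $c$ with $\psi(i/k)=\xi_i$. In particular, a nonconstant local minimum of $\En$ on $\mathcal P$ is a closed geodesic with $\mathcal I_c\geq0$.

\section{Flats through locally minimizing geodesics}\label{sec:flats}

\begin{defn}
For a unit vector $v\in TX$ define $\varphi_v\colon\HH\to X$ by $\varphi_v(q)=\exp(qv)$. We say that $v$ is \emph{flat}, and that $\varphi_v$ is a \emph{flat}, if
\[
\nabla d\varphi_v=0\qquad\text{and}\qquad d\varphi_v(p)=p\,d\varphi_v(1)\quad\text{for all }p\in\HH
\]
hold at every point of $\HH$.
\end{defn}

Thus a flat is a totally geodesic triholomorphic isometric immersion. The flat vectors form a compact set $\mathcal A$. The additive group $\HH$ acts continuously on $\mathcal A$ by $\tau_qv=(d\varphi_v)_q(1)$, and $\varphi_{\tau_qv}=\varphi_v(q+\cdot)$.

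In the next statement we rescale the metric so that the geodesics have length one.

\begin{prop}\label{prop:flat}
Let $U\subset\mathcal P$ be an open set on which $\En\geq\frac12$, let $Z=U\cap\{\En=\frac12\}$, and let $\gamma\in Z$. Then $v=\gamma'(0)$ is flat. If moreover $Z$ is compact, then all the loops $t\mapsto\varphi_v(q+t)$ with $q\in\Imm\HH$ belong to $Z$.
\end{prop}
\begin{proof}
For $q\in\Imm\HH$ consider the smooth vector field $Y_q=(qv_i^+)_i$ on $\mathcal P$, and put $\mathcal L=Y_I^2+Y_J^2+Y_K^2$. We claim that locally
\begin{equation}\label{eq:ineq}
\mathcal L\En\leq C|\nabla\En| .
\end{equation}
On the $i$-th segment of $c$ take the field $qc'(t)+(kt-i)\,qw_i(t)$, where $w_i$ is parallel with final value $v_{i+1}^+-v_{i+1}^-$. These pieces form a continuous field with value $qv_i^+$ at $x_i$. Its index form is $-\int\kappa(c',qc')+O(|\nabla\En|)$, and it bounds the Hessian of $\En$ on $Y_q$ from above. That Hessian differs from $Y_q^2\En$ by $O(|\nabla\En|)$. Summing over $q=I,J,K$ and using \eqref{eq:sum} gives \eqref{eq:ineq}.

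Next we show that the flows of the $Y_q$ preserve $Z$, by the method of Bony. By \cite[Th\'eor\`eme 2.1]{bony} it is enough to prove the following: if a closed coordinate ball $B=\{|x-y|\leq r\}\subset U$ meets $Z$ only in a point $z\in\partial B$, then $Y_I,Y_J,Y_K$ are tangent to $\partial B$ at $z$. Suppose that one of them is not, and let
\[
u=e^{-\lambda|x-y|^2}-e^{-\lambda r^2}.
\]
For large $\lambda$ we have $\mathcal Lu>C|\nabla u|$ on a small closed ball $D$ around $z$. For small $\epsilon>0$ the function $\En-\frac12-\epsilon u$ is positive on $\partial D$ and vanishes at $z$, so it has an interior minimum. There $\nabla\En=\epsilon\nabla u$ and $\mathcal L\En\geq\epsilon\mathcal Lu>C|\nabla\En|$, contradicting \eqref{eq:ineq}.

Every $c\in Z$ is a closed geodesic with $\mathcal I_c\geq0$. As in \cite{by}, equation \eqref{eq:sum} shows that the parallel fields $qc'$ lie in the kernel of $\mathcal I_c$. Hence they are Jacobi fields, that is
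\begin{equation}\label{eq:jac}
R(c',qc')c'=0\qquad\text{for all }q\in\HH .
\end{equation}
Let $c_s\in Z$ be a trajectory of $Y_q$. On each segment $\partial_sc_s$ and $qc_s'$ are Jacobi fields with the same boundary values. Therefore
\begin{equation}\label{eq:flow}
\partial_sc_s=qc_s',\qquad \nabla_sc_s'=\nabla_t(qc_s')=0 .
\end{equation}

Let $\xi_q$ be the vector field on $TX$ whose value at $w$ is the horizontal lift of $qw$. By \eqref{eq:flow}, the set $\Sigma=\{c'(t):c\in Z\}$ is locally preserved by the flows of $\xi_I,\xi_J,\xi_K$. It is also preserved by the geodesic flow, which is that of $\xi_1$. For unit quaternions $p,q$, the bracket $[\xi_p,\xi_q]$ at $w$ is the vertical vector
\[
-R(pw,qw)w=-R(w,p^{-1}qw)w,
\]
and this vanishes on $\Sigma$ by \eqref{eq:jac}. Applying the four flows successively to $v$ thus gives a map $\Psi$ from a neighbourhood of $0\in\HH$ to $\Sigma$ with $d\Psi(p)=\xi_p$. Its projection $\varphi$ to $X$ satisfies $d\varphi(p)=p\Psi$, and $\Psi$ is parallel along $\varphi$. So $\varphi$ coincides with $\varphi_v$, and the equations of a flat hold near $0$. By analyticity they hold on all of $\HH$.

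If $Z$ is compact, the flow of $Y_q$ on $Z$ is complete. By \eqref{eq:flow} it carries $\gamma$ at time one to $\varphi_v(q+\cdot)$.
\end{proof}

\section{Curvature along a flat}\label{sec:curv}

The aim of this section is to show that the normal bundle of a flat is always curved.

\begin{prop}\label{prop:notflat}
Let $X$ be irreducible and let $\varphi$ be a flat. Then the connection on $\varphi^*TX$ is not flat.
\end{prop}

We need an algebraic lemma. For a covariant tensor $U$ on a fibre of $E$, put $U'(z_1,\dots,z_m)=\overline{U(jz_1,\dots,jz_m)}$. Indices are contracted with $\varepsilon^{-1}$. The complete contraction $U\cdot U'$ equals $\pm|U|^2$.

\begin{lem}\label{lem:cubic}
Let $U$ be a symmetric cubic tensor and let $V=U'$. If the cubic polynomials $U$ and $V$ Poisson commute, then $U=0$.
\end{lem}
\begin{proof}
Put
\[
A_{abcd}=\varepsilon^{ef}(U_{abe}V_{cdf}-V_{abe}U_{cdf}).
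\]
This tensor is symmetric in $a,b$, in $c,d$, and under the exchange of the two pairs. Its full symmetrization is a nonzero multiple of the Poisson bracket, so
\[
A_{abcd}+A_{acbd}+A_{adbc}=0 .
\]
Contracting with $A^{abcd}$ gives $A\cdot A=-2A_{acbd}A^{abcd}$.

For four symmetric cubic tensors let $t(U_1,U_2,U_3,U_4)$ be their contraction along the edges of a tetrahedron, with one factor $\varepsilon^{-1}$ for each pair $i<l$. Exchanging $U_i$ and $U_{i+1}$ reverses exactly one edge, so $t$ is alternating. Now $A_{acbd}A^{abcd}$ is a sum of four terms $\pm t$, each of which has two arguments equal to $U$. Hence $A\cdot A=0$.

Since $V'=-U$ we have $A'=A$, and so $A=0$. Finally $\varepsilon^{ac}\varepsilon^{bd}A_{abcd}=2\,U\cdot V=\pm2|U|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:notflat}]
Suppose that $\varphi^*TX$ is flat, and trivialize $\varphi^*E$ by parallel sections. Then $\Omega$ becomes a bounded function on $\HH$. The complexified tangent space of the flat is $E_0\otimes S$, where $E_0$ has a constant basis $e_1$, $e_2=je_1$. Fix a basis of $S$ with $\varepsilon(s_1,s_2)=1$, and let $\partial_{a\alpha}$ be the derivative along $e_a\otimes s_\alpha$. The operator
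\[
\square=\partial_{11}\partial_{22}-\partial_{21}\partial_{12}
\]
is a nonzero multiple of the Laplacian of $\HH$.

Put $W_a=\Omega(e_a,\cdot,\cdot,\cdot)$, so that $W_2=-W_1'$. The Bianchi identity gives $\partial_{1\alpha}W_2=\partial_{2\alpha}W_1$, and hence $\square W_1=\square W_2=0$. By Liouville's theorem $W_1$ and $W_2$ are constant.

The next computation is the one behind the IHX relation of Rozansky--Witten theory, see \cite{hs}. Let $z$ be a constant section of $\varphi^*E$. The Bianchi and Ricci identities give
\begin{align*}
\partial_{a1}\partial_{b2}\Omega(z,z,z,z)&=(\nabla^2_{e_a\otimes s_1,\,z\otimes s_2}\Omega)(e_b,z,z,z)\\
&=(\nabla^2_{z\otimes s_2,\,e_a\otimes s_1}\Omega)(e_b,z,z,z)-\Omega\big(\Omega(e_a,z)e_b,z,z,z\big)\\
&\qquad-3\,\Omega\big(e_b,\Omega(e_a,z)z,z,z\big).
\end{align*}
In the last expression the first two terms are symmetric in $a$ and $b$. Therefore
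\[
\square\,\Omega(z,z,z,z)=\pm6\,\varepsilon^{-1}\big(W_1(z,z,\cdot),W_2(z,z,\cdot)\big).
\]
The right side is constant on $\HH$. A bounded function cannot have a nonzero constant Laplacian, so $W_1$ and $W_2$ Poisson commute. By Lemma \ref{lem:cubic} they vanish. This means that $R(w,\cdot)=0$ for every vector $w$ tangent to the flat, and in particular $\varphi^*\Theta=0$.

The map $\varphi\colon(\HH,I)=\CC^2\to(X,I)$ is holomorphic, so Lemma \ref{lem:theta} yields
\[
b\,\varphi^*(\sigma\wedge\bar\sigma)=-d\,\varphi^*(\sigma\wedge\eta).
\]
The left side is a nonzero constant multiple of the volume form, and $\varphi^*(\sigma\wedge\eta)$ is bounded. Stokes' theorem on large balls gives a contradiction.
\end{proof}

\section{Contraction of loops}\label{sec:contr}

We now show that a flat ruled by closed geodesics always contains an unstable one.

\begin{prop}\label{prop:unstable}
Let $X$ be irreducible and let $v$ be a flat vector with $\tau_1v=v$. Then for some $q\in\Imm\HH$ the index form of the closed geodesic $t\mapsto\varphi_v(q+t)$, $t\in\RR/\ZZ$, takes a negative value.
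\end{prop}
\begin{proof}
Suppose not, and let $\mathcal K\subset\mathcal A$ be the closure of the orbit of $v$. Every $w\in\mathcal K$ is the initial velocity of a closed geodesic $c_w$ of length one with nonnegative index form. Let $h(w)$ be the holonomy along $c_w$, a unitary map for the complex structure $I$. Let $\nu(w)$ be the multiplicity of its eigenvalue $1$.

\emph{Step 1: $\nu$ is constant on orbits.} Let $c=c_w$ and let $\psi$ be a periodic field along $c$. For each unit quaternion $q$ we have $\int\kappa(c',q\psi)\leq\|\nabla_t\psi\|^2$. The two equalities in \eqref{eq:bisec} then give
\begin{equation}\label{eq:bound}
\Big|\int\langle R(c',Ic')I\psi,\psi\rangle\Big|\leq2\|\nabla_t\psi\|^2 .
\end{equation}
Consider the geodesics $c_s(t)=\varphi_w(t+sI)$, and identify the fields along them by parallel transport in $s$. The operators $D_s=I\nabla_t$ form an analytic family of selfadjoint operators with fixed domain and compact resolvent, and $\partial_sD_s=IR(Ic_s',c_s')$. By Rellich's theorem \cite[Theorem VII.3.9]{kato}, their eigenvalues $\lambda(s)$ and unit eigenfields $\psi_s$ can be chosen analytic in $s$. By \eqref{eq:bound},
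\[
|\lambda'|=|\langle(\partial_sD_s)\psi_s,\psi_s\rangle|\leq2\lambda^2 .
\]
So an eigenvalue which vanishes for one $s$ vanishes for all $s$. The kernel of $D_s$ consists of the parallel fields, hence $\nu$ is constant in the direction $I$. The same argument applies to $J$ and $K$, and the real direction is clear.

\emph{Step 2: a logarithm of the holonomy.} The function $\nu$ is upper semicontinuous. Replace $\mathcal K$ by the subset where $\nu$ is maximal, which is compact and, by Step 1, invariant. Now $\nu$ is constant, so the eigenvalues of $h$ other than $1$ stay at a positive distance from $1$. Hence some point of the unit circle is never an eigenvalue, and there is a branch of the logarithm defined near the spectra of all the $h(w)$.

Fix $w\in\mathcal K$. Consider $V=\varphi_w^*TX$ on $\HH/\ZZ=S^1\times\RR^3$, with its connection $\nabla$ and its bounded curvature $F$. The holonomy $h$ is a section of $\operatorname{End}V$ which is parallel along the circles. Its covariant derivative is given by integrals of $F$ over the circles, and so is bounded. By the Cauchy formula, $\Phi=\log h$ and $\nabla\Phi$ are bounded too.

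\emph{Step 3: the curvature has mean zero.} The connection $\nabla'=\nabla+\Phi\,dt$ has trivial holonomy along every circle, and its curvature $F'$ is bounded. Its parallel transport identifies $V$ with the pullback of $V|_{t=0}$ under the projection to $\RR^3$. Let $\nabla''$ be the pullback of $\nabla|_{t=0}$. Its curvature $F''$ is bounded and $F''\wedge F''=0$. The difference $\nabla'-\nabla''$ is obtained by integrating $F'(\partial_t,\cdot)$ from $0$ to $t\in[0,1]$. Thus $\beta=\nabla-\nabla''$ is bounded. The Chern--Simons formula
\[
\tr F\wedge F=d\tr\big(\beta\wedge(F+F'')-\tfrac13\,\beta\wedge\beta\wedge\beta\big)
\]
expresses $\tr F\wedge F$ as the differential of a bounded form.

The form $F$ is invariant under the unit quaternions, hence anti-selfdual. So $\tr F\wedge F$ is a nonzero constant times $|F|^2\vol$, and Stokes' theorem gives
\[
\int_{S^1\times B(0,r)}|F|^2=O(r^2).
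\]
Since the volume grows like $r^3$, there are points $q_m\in\RR^3$ such that the integral of $|F|^2$ over $S^1\times B(q_m,m)$ is less than $1/m$. Let $w_\infty$ be a limit point of the sequence $\tau_{q_m}w$. Then $\varphi_{w_\infty}^*TX$ is flat, which contradicts Proposition \ref{prop:notflat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every loop satisfies $\mathrm{length}^2\leq2\En$, with equality at constant speed, so it is enough to treat the energy. On a product the energy is additive, and we can contract one component of the loop at a time. We may therefore assume that $X$ is irreducible.

By Subsection \ref{ssec:broken}, we must join every point of the compact set $\{\En\leq e\}\subset\mathcal P$ to a constant loop inside this set. The set is semianalytic, hence triangulable \cite{loj}. So it has finitely many components, and they are path connected. Suppose that a component $\mathcal C$ contains no constant loop. After rescaling, the minimum of $\En$ on $\mathcal C$ is $\frac12$.

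Let $U\subset\mathcal P$ be a neighbourhood of $\mathcal C$ which meets no other component. Then $\En\geq\frac12$ on $U$, and $Z=U\cap\{\En=\frac12\}$ is a nonempty compact subset of $\mathcal C$. Proposition \ref{prop:flat} provides a flat vector $v$ such that all the loops $\varphi_v(q+\cdot)$ with $q\in\Imm\HH$ lie in $Z$. Their index forms are nonnegative, which contradicts Proposition \ref{prop:unstable}.

Finally, any contraction of a member of a stable family passes through a loop close to the family and outside it. Such a loop has larger energy, so there is no stable family.
\end{proof}

\section{Flats in dimension eight}\label{sec:eight}

In this section $X$ is irreducible and $n=2$. We first prove that flats are rigid, and deduce that they close up. For compact trianalytic subvarieties, the corresponding deformation theory is due to Verbitsky \cite{ver}. We write $\nabla_p$ for the covariant derivative along a flat in the direction $p\in\HH$.

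\begin{lem}\label{lem:rigid}
Let $\psi$ be a vector field along a flat $\varphi_v$ such that $\nabla_p\psi=p\nabla_1\psi$ for all $p\in\HH$. Then $\psi$ is tangent to the flat.
\end{lem}
\begin{proof}
The normal bundle is parallel and $\HH$-invariant, so we may assume that $\psi$ is normal. Suppose that $\psi\neq0$. From $\nabla_I\psi=I\nabla_1\psi$ and $\nabla_K\psi=I\nabla_J\psi$ we get
\[
(\nabla_1^2+\nabla_I^2)\psi=-IF(1,I)\psi,\qquad(\nabla_J^2+\nabla_K^2)\psi=-IF(J,K)\psi .
\]
Since $F(J,K)=-F(1,I)$, the section $\psi$ is harmonic. For $f=|\psi|^2$ it follows that
\[
\Delta f=8|\nabla_1\psi|^2,\qquad|\nabla f|^2=4\sum_{p=1,I,J,K}\langle p\nabla_1\psi,\psi\rangle^2\leq\tfrac12f\Delta f .
\]
So $(1+f)^{-1}$ is a positive superharmonic function on $\RR^4$, as in the 't~Hooft ansatz for instantons. By the maximum principle it is at least a positive multiple of $|q|^{-2}$ for $|q|\geq1$. Thus $|\psi|$ grows at most linearly.

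For each $m$ there is then a point $q_m$ with $\psi(q_m)\neq0$ and
\[
|\psi|\leq(1+\tfrac1m)|\psi(q_m)|\quad\text{on }B(q_m,m).
\]
Otherwise a chain of such balls would produce exponential growth. Pass to a subsequence with $\tau_{q_m}v\to w$. By elliptic estimates, a subsequence of the sections $\psi(q_m+\cdot)/|\psi(q_m)|$ converges to a harmonic normal field $\psi_\infty$ along $\varphi_w$, whose norm attains its maximum $1$ at the origin. By the maximum principle $\psi_\infty$ is parallel.

The normal bundle has real rank four, so it is trivialized by the parallel fields $\psi_\infty$, $I\psi_\infty$, $J\psi_\infty$, $K\psi_\infty$. Then $\varphi_w^*TX$ is flat, contradicting Proposition \ref{prop:notflat}.
\end{proof}

\begin{prop}\label{prop:torus}
Every flat in $X$ factors through a compact torus $\HH/\Lambda$.
\end{prop}
\begin{proof}
The $7$-dimensional group $\mathcal G$ of Euclidean motions $q\mapsto qp+a$, with $|p|=1$, acts on $\mathcal A$ by reparametrizing flats. Let $v\in\mathcal A$ and let $O$ be a small piece of its orbit. It is a $7$-dimensional submanifold of the unit tangent bundle. Its tangent space at $v$ consists of the vectors whose horizontal and vertical parts lie in $\HH v$.

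We claim that $\mathcal A=O$ near $v$. Otherwise take $v_m\in\mathcal A\setminus O$ tending to $v$, and let $o_m$ be the nearest point of $O$ in a chart. A subsequence of $(v_m-o_m)/|v_m-o_m|$ converges to a vector $\zeta\notin T_vO$. At each point of $\HH$, the expression $d\varphi_w(p)-p\,d\varphi_w(1)$ is smooth in $w$ and vanishes for $w=v_m$ and $w=o_m$. So its derivative in the direction $\zeta$ vanishes. This says that the variation field $\psi$ of $\varphi_v$ in the direction $\zeta$ satisfies the hypothesis of Lemma \ref{lem:rigid}. The horizontal and vertical parts of $\zeta$ are $\psi(0)$ and $\nabla_1\psi(0)$, so they lie in $\HH v$. Hence $\zeta\in T_vO$, a contradiction.

The orbits of $\mathcal G$ are therefore open in the compact set $\mathcal A$, and so they are compact. The stabilizer of $v$ is a discrete cocompact group of motions of $\HH$. By Bieberbach's theorem it contains a lattice $\Lambda$ of translations.
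\end{proof}

The last step is a rank count on the restriction map to the torus. Mongardi \cite[Section 4]{mon} used this count to exclude tori from fixed loci of symplectic involutions; see \cite{sv} for trianalytic subvarieties.

\begin{proof}[Proof of Theorem \ref{thm:eight}]
By Propositions \ref{prop:flat} and \ref{prop:torus}, the geodesic $\gamma$ lies on a triholomorphic isometric immersion $f\colon T\to X$ of a flat $4$-torus. The kernel $\mathcal N$ of
\[
f^*\colon H^2(X,\QQ)\to H^2(T,\QQ)
\]
has codimension at most $b_2(T)=6$. For the complex structure $I$ it is a Hodge substructure, and $f^*\sigma\neq0$. So $\mathcal N$ is of type $(1,1)$, that is, orthogonal to $[\omega_J]$ and $[\omega_K]$ for the Beauville--Bogomolov form. The same argument for $J$ shows that $\mathcal N$ is orthogonal to $[\omega_I]$. The three classes thus lie in $\mathcal N^\perp\otimes\RR$, which has dimension at most $6$.

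By the local Torelli theorem \cite{beau} and Yau's theorem, hyperk\"ahler metrics of unit volume are locally parametrized, up to diffeomorphism, by the positive $3$-plane spanned by these classes. If $b_2(X)\geq7$, the planes contained in a rational subspace of dimension $6$ form a countable union of proper submanifolds of the Grassmannian.
\end{proof}

\begin{oss}
For $K3^{[2]}$-type the metrics of unit volume depend on $60$ parameters. Those with a locally minimizing closed geodesic lie in countably many submanifolds of dimension at most $9$.
\end{oss}

\section{Geodesics on fixed tori}\label{sec:ex}

Let a finite group act on $(X,I)$ preserving $\sigma$ and the K\"ahler class. By uniqueness in Yau's theorem it preserves the metric and $I,J,K$. The components of its fixed locus are then totally geodesic hyperk\"ahler submanifolds. On some of them the second variation can be controlled without knowing the metric of $X$.

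\begin{lem}\label{lem:crit}
Let $T$ be a complex $2$-torus with a finite \'etale map onto a component of the fixed locus, and give $T$ the induced metric. Assume that the pullback $N$ of the normal bundle is isomorphic to $(L\oplus L^{-1})^{\oplus(n-1)}$, where $c_1(L)^2=-2d<0$. If $T$ has a closed geodesic of length $\ell$ with
\begin{equation}\label{eq:short}
\ell^2<\frac\pi3\sqrt{\frac{\vol T}{d}},
\end{equation}
then one of its translates is locally minimizing in $X$.
\end{lem}
\begin{proof}
The metric of $T$ is Ricci-flat, hence flat. The connection of $N$ is anti-selfdual, hence Hermite--Einstein of slope zero. So $L$ has degree zero. By the uniqueness of Hermite--Einstein connections \cite{kob}, $N$ is isomorphic, with its connection, to $(L\oplus L^{-1})^{\oplus(n-1)}$, where $L$ has constant curvature. In a suitable orthonormal coframe this curvature is
\[
-2\pi i\mu\,(dx_1\wedge dx_2-dx_3\wedge dx_4),\qquad\mu=\sqrt{d/\vol T}.
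\]
By \eqref{eq:sum} we get $\kappa(v,w)\leq3\pi\mu|w|^2$ for $v$ a unit tangent vector and $w$ normal.

The curvature of $L$ is nondegenerate, so the holonomy of $L$ along the translates of the given geodesic takes every value in the unit circle. Choose a translate $\gamma$ on which it is $-1$, and parametrize $\gamma$ by arc length. Normal fields along $\gamma$ are antiperiodic in a parallel frame, whence
\[
\mathcal I_\gamma(\psi)\geq\Big(\frac{\pi^2}{\ell^2}-3\pi\mu\Big)\|\psi\|^2 .
\]
The coefficient is positive by \eqref{eq:short}. Since $T$ is totally geodesic and flat, tangent fields are $\mathcal I_\gamma$-orthogonal to normal ones, and on them $\mathcal I_\gamma(\psi)=\|\nabla_t\psi\|^2$.

So $\mathcal I_\gamma\geq0$, and its kernel is the tangent space to the critical manifold formed by the translates of $\gamma$. By the Morse--Bott lemma $\gamma$ is a local minimum of $\En$ on $\mathcal P$. Replacing a nearby loop by its inscribed broken geodesic does not increase the energy, so $\gamma$ is locally minimizing.
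\end{proof}

\begin{ex}\label{ex:fano}
Let $C=\{P=0\}\cong\CC/(\ZZ+\tau\ZZ)$ be a smooth plane cubic. Let $X$ be the variety of lines on the smooth cubic fourfold
\[
P(x_0,x_1,x_2)+P(x_3,x_4,x_5)=0 .
\]
It is of $K3^{[2]}$-type \cite{bd}, and we give it the Ricci-flat metric in the Pl\"ucker class. Multiplication of $x_3,x_4,x_5$ by a primitive cube root of unity induces a symplectic automorphism. Its fixed locus is the surface $T=C\times C$ of lines joining the two copies of $C$, see \cite{nami,fu}.

Consider the line joining $p$ and $p'$. Move $p$ in the direction of a vector $u$ from the second summand $\CC^3$, taken modulo $p'$. The line stays on the cubic to first order exactly when $dP_{p'}(u)=0$. Since $T_C$ is trivial, these deformations form the line bundle $L=\mathcal O(1,-1)$. The other nontrivial eigenbundle is $L^{-1}$ by symmetry. Thus $N=L\oplus L^{-1}$ and $d=9$.

The Pl\"ucker class restricts to $\mathcal O(1,1)$. So $T$ is a product of two flat tori of area $3$, and \eqref{eq:short} reads $\ell^2<\pi/3$. The lattice vector $(r,s)\in\ZZ^2\subset\CC^2$ has $\ell^2=3(r^2+s^2)/\Imm\tau$. Hence $X$ has a locally minimizing closed geodesic as soon as $\Imm\tau\geq3$. As $\Imm\tau\to\infty$, it has simple ones of arbitrarily many different lengths.
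\end{ex}

For larger $n$ we use the following known facts. Let $G=\langle g\rangle\cong\ZZ/3$ act on an abelian surface $A$ by symplectic group automorphisms.
\begin{itemize}
\item The equivariant derived category $D^b_G(A)$ is equivalent to the derived category of the K3 surface which resolves $A/G$ \cite{bkr}.
\item A $G$-invariant geometric stability condition on $A$ induces one in the distinguished component for this K3 surface. An equivariant object is semistable if and only if the underlying object is \cite[Sections 2 and 6]{bo}.
\item For a primitive class $\mathbf v$ with $\mathbf v^2=2n-2>0$ and a stability condition on no wall, the moduli space of stable objects is a projective manifold of $K3^{[n]}$-type \cite{bm,yos}.
\item If $\mathcal M$ is a nondegenerate line bundle on $A$, the pullback of its Fourier--Mukai transform by the isogeny $\phi_{\mathcal M}\colon A\to\hat A$ is, up to shift, a sum of $|\chi(\mathcal M)|$ copies of $\mathcal M^{-1}$ \cite[Proposition 3.11]{muk}.
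\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
The case $n=2$ is Example \ref{ex:fano}. In general let $C=\CC/(\ZZ+\tau\ZZ)$ have no complex multiplication. Let $A\subset C^3$ be the kernel of the sum, and let $g$ permute the coordinates cyclically. The kernels $C_1,C_2,C_3$ of the three projections are permuted by $g$, and $C_i\cdot C_l=1$ for $i\neq l$. Put $M=\mathcal O(aC_1-bC_2)$ and $\mathcal M=g^*M\otimes M^{-1}$. Then $\chi(\mathcal M)=-(n-1)$.

For $\xi\in\hat A$ let $M_\xi=M\otimes\xi$, and consider the equivariant bundle $B_\xi=\bigoplus_l g^{l*}M_\xi$. Its class $\mathbf v$ has square $2(n-1)$. Line bundles on an abelian surface are stable up to shift, so the $B_\xi$ are semistable.

Choose a very general invariant stability condition. Suppose that $\mathbf v$ is a sum of two classes of the same phase, and let $\mathbf v_1$ be one of them. The class on $A$ underlying $\mathbf v_1$ is then $\lambda$ times the one underlying $\mathbf v$, with $0<\lambda<1$. Its rank $3\lambda$ is an integer, and by adjunction so is $(\mathbf v_1,\mathbf v)=2\lambda(n-1)$. This is impossible because $3\nmid n-1$. So $\mathbf v$ is primitive, the stability condition lies on no wall, and the moduli space $X$ is projective of $K3^{[n]}$-type.

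Tensoring with the characters of $G$ gives a symplectic action of $\ZZ/3$ on $X$ which fixes the points $B_\xi$. The decomposition of the tangent space into eigenspaces is
\[
\operatorname{Ext}^1_G(B_\xi,B_\xi)=\bigoplus_{l=0}^2H^1(A,g^{l*}M_\xi\otimes M_\xi^{-1}).
\]
The invariant summand is $H^1(A,\mathcal O)$, so $\xi\mapsto B_\xi$ is \'etale onto a component of the fixed locus. The summands with $l=1$ form the pullback of the Fourier--Mukai transform of $\mathcal M$ by the isogeny $g^*-1$ of $\hat A$. Those with $l=2$ form the dual bundle. Multiplication by $n-1$ on $\hat A$ factors through $\phi_{\mathcal M}$. After composing with it, we are in the situation of Lemma \ref{lem:crit}, with $T=\hat A\cong C\times C$ and with $d>0$ independent of $\tau$.

Give $X$ the Ricci-flat metric in an invariant ample class. As $C$ has no complex multiplication, the induced metric on $T$ is the Hermitian form $Q/\Imm\tau$ for a real positive symmetric matrix $Q$, and $\vol T=\det Q$. By Hermite's bound some nonzero vector of $\ZZ^2\subset\CC^2$ has
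\[
\ell^2\leq\frac{2}{\sqrt3}\,\frac{\sqrt{\vol T}}{\Imm\tau}.
\]
For $\Imm\tau$ large this implies \eqref{eq:short}, and Lemma \ref{lem:crit} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bm} A. Bayer, E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
\bibitem{beau} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).
\bibitem{bd} A. Beauville, R. Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris 301 (1985).
\bibitem{bo} T. Beckmann, G. Oberdieck, \emph{Equivariant categories of symplectic surfaces and fixed loci of Bridgeland moduli spaces}, arXiv:2006.13899.
\bibitem{bony} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).
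\bibitem{bou} J.-P. Bourguignon, \emph{Sur les g\'eod\'esiques ferm\'ees des vari\'et\'es quaternioniennes de dimension 4}, Math. Ann. 221 (1976).
\bibitem{by} J.-P. Bourguignon, S.-T. Yau, \emph{Sur les m\'etriques riemanniennes \`a courbure de Ricci nulle sur le quotient d'une surface K3}, C. R. Acad. Sci. Paris 277 (1973).
\bibitem{bkr} T. Bridgeland, A. King, M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).
\bibitem{fu} L. Fu, \emph{Classification of polarized symplectic automorphisms of Fano varieties of cubic fourfolds}, arXiv:1303.2241.
\bibitem{gd} P. Gao, M. R. Douglas, \emph{Geodesics on Calabi--Yau manifolds and winding states in nonlinear sigma models}, arXiv:1301.1687.
\bibitem{hs} N. Hitchin, J. Sawon, \emph{Curvature and characteristic numbers of hyper-K\"ahler manifolds}, Duke Math. J. 106 (2001).
\bibitem{kato} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.
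\bibitem{kob} S. Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.
\bibitem{loj} S. \L ojasiewicz, \emph{Triangulation of semi-analytic sets}, Ann. Scuola Norm. Sup. Pisa 18 (1964).
\bibitem{lye} J. O. Lye, \emph{Geodesics on a K3 surface near the orbifold limit}, arXiv:2209.04814.
\bibitem{mil} J. Milnor, \emph{Morse theory}, Princeton University Press, 1963.
\bibitem{mon} G. Mongardi, \emph{Symplectic involutions on deformations of $K3^{[2]}$}, Cent. Eur. J. Math. 10 (2012).
\bibitem{muk} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem{nami} Y. Namikawa, \emph{Deformation theory of singular symplectic $n$-folds}, Math. Ann. 319 (2001).
\bibitem{oli} G. Oliveira, \emph{Electrostatics and geodesics on K3 surfaces}, arXiv:2302.08354.
\bibitem{sal} S. Salamon, \emph{Quaternionic K\"ahler manifolds}, Invent. Math. 67 (1982).
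\bibitem{sv} A. Soldatenkov, M. Verbitsky, \emph{$k$-symplectic structures and absolutely trianalytic subvarieties in hyperk\"ahler manifolds}, arXiv:1409.1100.
\bibitem{ver} M. Verbitsky, \emph{Deformations of trianalytic subvarieties of hyperk\"ahler manifolds}, arXiv:alg-geom/9610010.
\bibitem{yos} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
\end{thebibliography}

\end{document}
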